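\documentclass[11pt]{amsart}

\title[Goeritz groups for reducible Heegaard splittings]
{Finite presentability of Goeritz groups for reducible Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57K30; 57K20, 20F65.}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\Nbd}{\operatorname{Nbd}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathcal T}

\begin{document}

\begin{abstract}
The Goeritz group of every reducible genus-$2$ Heegaard splitting is known to be finitely presented.
We show that the opposite holds in all higher genera.
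If a closed orientable $3$-manifold has no $S^2 \times S^1$ summand, then none of its reducible Heegaard splittings of genus at least $3$ has a finitely presented Goeritz group.
The same conclusion holds for every stabilized splitting of genus $g \geq 3$ of any closed orientable $3$-manifold other than the connected sum of $g-1$ copies of $S^2 \times S^1$.
Both statements follow from a criterion which asks only for three disjoint disks, and which does not require the splitting to be reducible.
\end{abstract}

\maketitle

\section*{Introduction}

Suppose that a closed orientable $3$-manifold $M$ is divided by a surface $\Sigma$ of genus $g$ into two handlebodies $V$ and $W$.
The {\it Goeritz group} of the Heegaard splitting $(V, W; \Sigma)$ is the group of orientation-preserving mapping classes of $\Sigma$ that extend over both $V$ and $W$.
A separating sphere which meets $\Sigma$ in one essential circle is called a {\it Haken sphere}, and a splitting of genus $g \geq 2$ is {\it reducible} if it has one.
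A Haken sphere expresses the splitting as a connected sum of two splittings of positive genus.
The splitting is {\it stabilized} if one of the two can be taken to be the genus-$1$ splitting of the $3$-sphere.
We call a splitting a {\it double} if the same curves bound disks in its two handlebodies.
A double of genus $n$ is the standard splitting of the connected sum of $n$ copies of $S^2 \times S^1$.

Minsky \cite[Question 5.1]{Gor07} asked when the Goeritz group is finite, finitely generated, or finitely presented.
For reducible splittings of genus $2$ the answer is known.
Following Scharlemann \cite{Sch04}, finite presentations for the $3$-sphere were given by Akbas \cite{Akb08} and Cho \cite{Cho08}.
A series of papers of Cho and Koda, completed in \cite{CK19}, shows that the Goeritz group of every reducible genus-$2$ splitting is finitely presented.
These results come from actions on complexes of Haken spheres and of disks.
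The genus-$2$ complexes of Haken spheres are now understood as well, the last case being that of lens spaces in Cho-Koda \cite{CK18}.

In higher genus, most of the work concerns finite generation.
It was proved for the genus-$3$ splitting of the $3$-sphere by Freedman-Scharlemann \cite{FS18}, and for the genus-$3$ splittings of connected sums of two lens spaces by Chen-Zou \cite{CZ24}.
Johnson \cite{Joh11} proved it for the splitting obtained by stabilizing once a genus-$n$ splitting of distance greater than $2n+2$.
For the $3$-sphere, a proof in all genera has been announced by Iguchi \cite{Igu26}.

In this paper, we answer the question of finite presentability for all reducible splittings of manifolds with no $S^2 \times S^1$ summand.
Our main result is the following.

\begin{theorem}
\label{thm:main}
Let $(V, W; \Sigma)$ be a reducible Heegaard splitting of genus $g \geq 2$ of a closed orientable $3$-manifold $M$, and let $\mathcal G$ be its Goeritz group.
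\begin{enumerate}
\item If $M$ has no $S^2 \times S^1$ summand, then $\mathcal G$ is finitely presented if and only if $g = 2$.
\item If $g \geq 3$ and some Haken sphere divides the splitting into two summands neither of which is a double, then $\mathcal G$ is not finitely presented.
\item If $g \geq 3$, the splitting is stabilized, and $M$ is not the connected sum of $g-1$ copies of $S^2 \times S^1$, then $\mathcal G$ is not finitely presented.
\end{enumerate}
\end{theorem}

The ``if'' part of (1) is the theorem of \cite{CK19}.
By (1), none of the finitely generated groups of \cite{FS18}, \cite{CZ24} and \cite{Joh11} is finitely presented.
The failure is not caused by stabilization, since it occurs already for a minimal genus splitting of a connected sum of three lens spaces.
Some restriction on $S^2 \times S^1$ summands is necessary, because the Goeritz group of a double is the handlebody group, which is finitely presented \cite{Waj98}.
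The reducible splittings of genus at least $3$ not covered by (2) are the sums of a single splitting having no Haken sphere with copies of the genus-$1$ splitting of $S^2 \times S^1$.
We do not classify these.

We point out that Theorem \ref{thm:main} contradicts the main result of Iguchi \cite{Igu24}, which asserts that the groups in Johnson's theorem are finitely presented.
We do not examine the argument of \cite{Igu24} here.
As a check, the remark at the end of the paper shows, by an elementary computation independent of everything else, that the two subgroups from which Johnson builds these groups already fail to be finitely presented.

Theorem \ref{thm:main} is deduced from a criterion in which no Haken sphere appears.
Recall that a group is of {\it type $FP_2$} if it acts freely and cocompactly on a connected $2$-complex $K$ with $H_1(K; \Z) = 0$.
Every finitely presented group is of type $FP_2$.

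\begin{theorem}
\label{thm:criterion}
Let $(V, W; \Sigma)$ be a Heegaard splitting of a closed orientable $3$-manifold.
Let $D, D' \subset V$ and $E \subset W$ be pairwise disjoint properly embedded disks whose boundaries together do not separate $\Sigma$.
Suppose that $\partial D$ bounds no disk in $W$ and that $\partial E$ bounds no disk in $V$.
Then the Goeritz group is not of type $FP_2$, and neither is any subgroup of it that contains all eyeglass twists.
\end{theorem}

Eyeglass twists are recalled in Section \ref{sec:eyeglass}.
They are isotopic to the identity in $M$, so the theorem also covers the kernel of the map from the Goeritz group to the mapping class group of $M$.
When $M$ has no $S^2 \times S^1$ summand, the conditions that $\partial D$ and $\partial E$ bound no disks on the other side are automatic.
The theorem then applies, whether the splitting is reducible or not, whenever $\Sigma$ is obtained from a connected separating surface by adding at least two tubes on one side and at least one on the other.

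For $g \geq 3$, the {\it sphere complex} of a splitting has as vertices the isotopy classes of the circles in which Haken spheres meet $\Sigma$, and its simplices are given by disjointness.
Its genus-$2$ counterpart is contractible for the $3$-sphere and for connected sums, see the introduction of \cite{CK18}.
This does not persist in genus $3$.

\begin{corollary}
\label{cor:complex}
Let $M$ be the $3$-sphere, a lens space or a connected sum of lens spaces.
Then the sphere complex of a genus-$3$ Heegaard splitting of $M$ is either disconnected or has nontrivial fundamental group.
\end{corollary}

For the $3$-sphere and for sums of two lens spaces, the complex is connected by Zupan \cite{Zup20} and Chen-Zou \cite{CZ24}, so the second alternative holds.

The idea of the proof of Theorem \ref{thm:criterion} is as follows.
Compressing $\Sigma$ along $E$ gives a surface $S$ with two marked points, and $S$ bounds the handlebody $W_0$ obtained by cutting $W$ along $E$.
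Each disk of $V$ disjoint from $E$ and non-separating in $S$ gives two commuting eyeglass twists, which move the two marked points around parallel circles.
If the Goeritz group is finitely presented, their commutator is filled by cells of bounded size.
We map this filling to the Teichm\"uller space of the marked surface.
An intersection number then shows that, somewhere in the filling, both marked points lie on a prescribed closed geodesic.
At that place, the disks of $V$ and the disks of $W_0$ must twist by nearly the same amount around any curve which misses the geodesic and crosses all of these disks.
Finally we construct examples in which the two amounts are arbitrarily far apart.
The tools we borrow are the subsurface projections of Masur-Minsky \cite{MM00} and a bound on twisting due to Masur-Schleimer \cite{MS13}.

Throughout the paper, a {\it curve} is an essential simple closed curve, and a {\it meridian} of a handlebody is a curve in its boundary that bounds a disk in it.
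Two curves or arcs {\it cross} if their geometric intersection number is positive.
We write $\tau_x$ for the Dehn twist about $x$, and $\Nbd(X)$ for a regular neighborhood of $X$.
When a handlebody is cut along a disk, the two copies of the disk in the new boundary are called its {\it scars}.

\section{The disk-busting curves}
\label{sec:disk-busting}

Let $e$ be a non-peripheral curve in a surface $F$ of negative Euler characteristic, and let $x$ and $y$ be curves or essential arcs that cross $e$.
We denote by $\tw^F_e(x, y)$ their distance in the annular subsurface projection at $e$, see \cite[Section 2.4]{MM00}.
Up to a bounded error, it is the number of times that lifts of $x$ and $y$ joining the two ends of the annular cover of $F$ at $e$ meet each other.
We use the following standard properties.

\begin{enumerate}
\item[(T1)] The function $\tw^F_e$ satisfies the triangle inequality.
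The number $\tw^F_e(x, y)$ is bounded above in terms of the intersection number of $x$ and $y$, independently of $e$.
\item[(T2)] $\tw^F_e(x, \tau_e^n(x))$ tends to infinity with $n$.
\item[(T3)] Let $X \subset F$ be a $\pi_1$-injective subsurface in which $e$ is non-peripheral, and let $x \subset X$ be a curve crossing $e$.
Let $y$ be a curve in $F$ forming no bigon with $\partial X$.
Then $y$ crosses $e$ in $F$ if and only if some component $y'$ of $y \cap X$ crosses $e$ in $X$.
For any such $y'$, the numbers $\tw^F_e(x, y)$ and $\tw^X_e(x, y')$ differ by at most a universal constant.
\end{enumerate}
Property (T3) holds because the annular cover of $X$ embeds in that of $F$, and a lift of $y$ that leaves the smaller cover never returns to it.

A curve in the boundary of a handlebody $U$ is {\it disk-busting} in $U$ if it crosses every meridian of $U$.

\begin{lemma}[Theorem 10.1 \cite{MS13}]
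\label{lem:bounded}
If $e$ is disk-busting in a handlebody $U$ of genus at least $2$, then the set of meridians of $U$ has bounded diameter with respect to $\tw^{\partial U}_e$.
\end{lemma}

Together with (T1) and (T2), the lemma shows that if $e$ is disk-busting and $x$ is a curve crossing $e$, then $\tau_e^n(x)$ is disk-busting for all large $n$.

The next lemma is well known.
It is important that only one disk is cut.

\begin{lemma}
\label{lem:wave}
Let $\Delta$ be a non-separating disk in a handlebody $U$ of genus at least $2$, and let $U_0$ be the result of cutting $U$ along $\Delta$.
Let $y$ be a meridian of $U$ which crosses $\partial \Delta$ and meets it minimally.
Then some arc of $y$ cut off by $\partial \Delta$ has both ends on one scar, and closes up through that scar to a meridian of $U_0$.
\end{lemma}

\begin{proof}
Take a disk bounded by $y$ that meets $\Delta$ only in arcs.
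An outermost subdisk gives an arc $\omega$ of $y$ with both ends on one scar $\Delta^+$, which closes up to a circle bounding a disk in $U_0$.
Suppose that this circle is inessential in $\partial U_0$.
Then $\omega$ cuts off a disk $\delta$ from the complement of $\Delta^+$ in $\partial U_0$.
By minimality, $\delta$ contains the other scar $\Delta^-$.
An arc of $y$ that leaves $\Delta^-$ stays in the annulus $\delta - \Delta^-$.
By minimality again it does not return to $\Delta^-$, and so it ends on $\Delta^+$.
Counting $\omega$ as well, we find more endpoints on $\Delta^+$ than on $\Delta^-$, which is impossible.
\end{proof}

Let $x$ and $\gamma$ be curves in $\partial U$ that meet transversely in one point, where $U$ has genus at least $2$.
We write $[x, \gamma]$ for the boundary of the one-holed torus $\Nbd(x \cup \gamma)$.
If this torus contains a meridian, then $[x, \gamma]$ is itself a meridian, and it crosses neither $x$ nor $\gamma$.
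Consequently,
\begin{equation}
\label{eq:commutator}
\text{if every meridian crosses $x$ or $\gamma$, then $[x, \gamma]$ is disk-busting.}
\end{equation}

\begin{lemma}
\label{lem:existence}
Let $U$ be a handlebody of genus at least $2$, and let $x$ be a non-separating curve in $\partial U$ which is not a meridian.
Then there is a curve $\gamma$ meeting $x$ in one point such that $[x, \gamma]$ is disk-busting in $U$.
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be a maximal collection, possibly empty, of disjoint non-isotopic meridians disjoint from $x$.
Extend $\mathcal Q \cup \{x\}$ to a pants decomposition.
Using Dehn-Thurston coordinates, choose a multicurve $\nu$ which misses $x$, contains no curve of the decomposition, and has intersection number two with each curve of the decomposition other than $x$.
In each component of $\partial U - \mathcal Q$ that is a pair of pants, any two boundary circles are joined by an arc of $\nu$.

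Choose a curve that meets $x$ once and crosses every component of $\nu$.
For instance, apply a high power of a pseudo-Anosov map of $\partial U - x$ to any curve meeting $x$ once.
Let $\gamma$ be its image under a high power of the product of the twists about the components of $\nu$.
Then $\gamma$ meets $x$ once.
We represent all curves by geodesics in a hyperbolic metric.
As $\gamma$ follows each component of $\nu$ for several turns, it crosses every curve of $\mathcal Q$ and contains a parallel copy of each of the arcs above.

By \eqref{eq:commutator}, it suffices to show that a meridian $y$ disjoint from $x$ crosses $\gamma$.
This is clear if $y \in \mathcal Q$.
Otherwise $y$ crosses $\mathcal Q$, by maximality.
An outermost disk gives an arc $\omega$ of $y - \mathcal Q$ with both ends on the same side of a curve of $\mathcal Q$, such that surgery of that curve along $\omega$ produces two meridians.
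These are disjoint from $x$ and from $\mathcal Q$, so they are isotopic to curves of $\mathcal Q$.
Hence the component of $\partial U - \mathcal Q$ containing $\omega$ is a pair of pants, and $\omega$ separates its other two boundary circles.
The arc of $\gamma$ joining those circles meets $\omega$.
\end{proof}

\section{The eyeglass twists and the Teichm\"uller space}
\label{sec:eyeglass}

Suppose that a meridian $a$ of $V$, a meridian $\mu$ of $W$ and a third curve $a'$ bound a pair of pants in $\Sigma$.
Then $\mu \cup a'$ bounds an annulus in $V$, and $a \cup a'$ bounds an annulus in $W$.
Hence $\tau_a \tau_\mu \tau_{a'}^{-1}$ extends over each handlebody as a product of a disk twist and an annulus twist.
This element of the Goeritz group is an {\it eyeglass twist} of Freedman-Scharlemann \cite{FS18}, see also \cite[Lemma 2.5]{Zup20}.

In this section, $(V, W; \Sigma)$ is a splitting of genus $g \geq 3$, and $G$ is a subgroup of its Goeritz group that contains all eyeglass twists.
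We fix a non-separating disk $E$ in $W$ and put $\mu = \partial E$.
Let $W_0$ be the result of cutting $W$ along $E$, and let $S = \partial W_0$.
This is a closed surface of genus $g - 1 \geq 2$.
We shrink the scars of $E$ to points $p$ and $q$, and identify
\[
S^\circ = S - \{p, q\} = \Sigma - \mu .
\]
A circle in $S^\circ$ can thus be regarded as lying in $\Sigma$ or in $S$.

Let $\Gamma$ be the mapping class group of $S$ relative to $p$ and $q$.
By the Birman exact sequence, the kernel $P$ of the map from $\Gamma$ to the mapping class group of $S$ is the fundamental group of the space of ordered pairs of distinct points of $S$.
Let $\T$ be the space of hyperbolic metrics $\rho$ on the {\it closed} surface $S$, modulo isotopies fixing $p$ and $q$.
It is the Teichm\"uller space of $(S, p, q)$, and so it is a contractible manifold on which $\Gamma$ acts properly.
The subgroup $P$ acts freely.
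The quotient $\T / P$ is the bundle over the Teichm\"uller space of $S$ whose fiber over a hyperbolic surface is the space of ordered pairs of distinct points of that surface.
We refer to \cite{FM12} for background.

An element of $G$ that preserves $\mu$ and each of its sides induces an element of $\Gamma$.
Let $H$ be the subgroup of $G$ consisting of those for which the induced element lies in $P$.
Through $P$, the group $H$ acts on $\T$.

By a {\it $\rho$-straight curve} we mean a simple closed $\rho$-geodesic in $S$, pushed slightly off $p$ and $q$ if it passes through them.
It is a curve in $S^\circ$.

\begin{lemma}
\label{lem:map}
Suppose that $G$ is of type $FP_2$.
Then there are a connected $2$-complex $K$ with $H_1(K; \Z) = 0$ on which $H$ acts, an $H$-equivariant map $\Phi : K \to \T$, and a number $N$ with the following property.
For each metric $\rho$ with $[\rho] \in \Phi(K)$, there are a meridian $y$ of $V$ meeting $\mu$ minimally, a meridian $w$ of $W_0$, and a collection of $\rho$-straight curves filling $S$, such that each curve $\alpha$ of the collection satisfies:
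\begin{enumerate}
\item in $S^\circ$, the intersection number of $\alpha$ with each component of $y - \mu$ is at most $N$, and
\item in $S$, the intersection number of $\alpha$ with $w$ is at most $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first define a map $r : G \to \Gamma$, following the projection of markings in \cite{MM00}.
Fix a finite set $\mathfrak m$ of curves in $\Sigma$, consisting of one meridian $y_0$ of $V$ and some meridians of $W$ that fill $\Sigma$.
For $u \in G$, let $\mathcal A_u$ be the set of isotopy classes of the arcs and curves in $S^\circ$ obtained by putting the curves of $u(\mathfrak m)$ in minimal position with $\mu$ and cutting along $\mu$.
We discard $\mu$ itself if it occurs.
The system $\mathcal A_u$ fills $S^\circ$, and $\mathcal A_{hu} = h(\mathcal A_u)$ for $h \in H$.

The arcs coming from a single curve are disjoint, so the cardinality of $\mathcal A_u$ is bounded independently of $u$.
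For $s \in G$, the intersection number of a member of $\mathcal A_u$ with a member of $\mathcal A_{us}$ is at most the largest intersection number of a curve of $\mathfrak m$ with a curve of $s(\mathfrak m)$.
Taking $s = 1$, we see that the systems $\mathcal A_u$ fall into finitely many $\Gamma$-orbits.
Fix one representative of each orbit, and choose $r(u) \in \Gamma$ so that $r(u)^{-1}(\mathcal A_u)$ is one of the representatives.
We make the choice once for each coset $Hu$, and extend it by $r(hu) = h \, r(u)$.

For a fixed $s$, the systems $r(u)^{-1}(\mathcal A_{us})$ have bounded intersection with one of finitely many filling systems, so there are only finitely many of them.
The element $r(u)^{-1} r(us)$ carries a representative onto such a system, and a filling system has finite stabilizer.
Therefore
\begin{equation}
\label{eq:finite}
\{\, r(u)^{-1} r(us) \mid u \in G \,\} \text{ is finite for each } s \in G .
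\end{equation}

As $G$ is of type $FP_2$, we can attach finitely many free $G$-orbits of $2$-cells to the Cayley graph of a finite generating set so as to obtain a complex $K$ with $H_1(K; \Z) = 0$.
Fix $t_0 \in \T$, and put $\Phi(u) = r(u) t_0$ for each vertex $u$.
For each $f \in \Gamma$, choose a path from $t_0$ to $f t_0$.
Map the edge from $u$ to $us$ to the $r(u)$-translate of the path chosen for $r(u)^{-1} r(us)$.
Next, give each $2$-cell a base vertex, in a $G$-equivariant way.
If a $2$-cell is based at $u$, then by \eqref{eq:finite} the image of its boundary is the $r(u)$-translate of one of finitely many loops.
Fill each of these loops with a singular disk in $\T$, and use the translates of these disks to define $\Phi$ on the $2$-cells.
The map $\Phi$ is $H$-equivariant, and there is a compact set $Q \subset \T$ such that
\[
\Phi(K) \subset \bigcup_{u \in G} r(u) Q .
\]

Fix a finite set $\mathfrak n$ of curves filling $S$.
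For a metric $\rho$, let $\mathcal B(\rho)$ be the finite set of isotopy classes in $S^\circ$ of the $\rho$-straight curves that are isotopic in $S$ to members of $\mathfrak n$.
Closed geodesics vary continuously with the metric, so $\mathcal B(\rho') \subset \mathcal B(\rho)$ for all $\rho'$ near $\rho$.
Hence the union $\mathcal B$ of the sets $\mathcal B(\rho)$ with $[\rho] \in Q$ is finite.
Let $N$ be the largest intersection number of a member of $\mathcal B$ with a member of one of the representative systems.

Now let $[\rho] \in r(u) Q$.
Then $r(u)(\mathcal B)$ contains $\rho$-straight curves that fill $S$, and each of them has intersection number at most $N$ with each member of $\mathcal A_u$.
Since $u$ extends over $V$, the curve $y = u(y_0)$ is a meridian of $V$, and (1) holds.
Since $u$ extends over $W$, the set $u(\mathfrak m)$ contains a meridian of $W$ that crosses $\mu$.
By Lemma \ref{lem:wave}, some arc in $\mathcal A_u$ closes up at $p$ or $q$ to a meridian $w$ of $W_0$.
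This gives (2).
\end{proof}

The next lemma is where the eyeglass twists and the vanishing of $H_1(K; \Z)$ are used.

\begin{lemma}
\label{lem:geodesic}
Let $\Phi : K \to \T$ be as in Lemma \ref{lem:map}.
Let $a \subset S^\circ$ be a meridian of $V$, and let $c$ be a curve in $S$ which passes through $p$ and $q$ and meets $a$ transversely in one point.
Then $c$ is a geodesic for some metric $\rho$ with $[\rho] \in \Phi(K)$.
\end{lemma}

\begin{proof}
Let $Z \subset \T$ be the set of classes $[\rho]$ for which the $\rho$-geodesic isotopic to $c$ in $S$ contains both $p$ and $q$.
This set is $P$-invariant.
Its image in $\T / P$ is the subbundle whose fiber consists of the pairs of distinct points on that geodesic.
Thus $Z$ is a closed subset and a submanifold of codimension two.
Along $Z$, the isotopy class of the geodesic relative to $p$ and $q$ is locally constant.
Hence
\[
Z_c = \{\, [\rho] \in \T \mid c \text{ is a $\rho$-geodesic} \,\}
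\]
is a nonempty union of components of $Z$.
We must show that $\Phi(K)$ meets $Z_c$.

Choose an annulus $R \subset S$ with core $a$, such that $R \cap c$ is the arc of $c$ from $p$ to $q$ that meets $a$.
Its boundary circles $\ell_p$ and $\ell_q$ meet $c$ transversely, and only at $p$ and $q$ respectively.
Let $a_p$ and $a_q$ be parallel copies of $\ell_p$ and $\ell_q$ just outside $R$.
In $\Sigma$, each of $a_p$ and $a_q$ bounds a pair of pants together with $a$ and $\mu$.
So we have two commuting eyeglass twists
\[
h_p = \tau_a \tau_\mu \tau_{a_p}^{-1}, \qquad h_q = \tau_a \tau_\mu \tau_{a_q}^{-1} .
\]
On $(S, p, q)$, the first pushes $p$ once around $\ell_p$, and the second pushes $q$ once around $\ell_q$.
Thus they belong to $H$, and their images generate a subgroup $A \cong \Z^2$ of $P$.

The manifold $\T / A$ is homotopy equivalent to a torus.
Let $Z'$ be the image of $Z_c$ in it, which is a union of components of $Z / A$.
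Fix a metric for which $c$ is a geodesic.
The corresponding fiber of $\T / P$ contains the torus $\ell_p \times \ell_q$.
This torus has fundamental group $A$, so it lifts to a torus in $\T / A$ which passes through the class of the chosen metric and generates $H_2(\T / A; \Z)$.
The lift meets $Z / A$ transversely in exactly one point, namely $(p, q)$, and this point lies in $Z'$.
Therefore every cycle representing a generator of $H_2(\T / A; \Z)$ has odd intersection number with $Z'$.

Choose a vertex $v$ of $K$, and edge paths $\lambda_p$ and $\lambda_q$ from $v$ to $h_p v$ and $h_q v$.
As $h_p$ and $h_q$ commute, the path
\[
\lambda = \lambda_p \cdot h_p(\lambda_q) \cdot h_q(\lambda_p)^{-1} \cdot \lambda_q^{-1}
\]
is closed, and so it bounds a $2$-chain $\sigma$ in $K$.
The chain $\Phi(\sigma)$ projects to a cycle in $\T / A$.
Since $\T$ is contractible, the class of this cycle does not change if we replace $\Phi(\sigma)$ by a singular disk bounded by $\Phi(\lambda)$.
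Such a disk projects to a singular torus inducing an isomorphism onto $A$, so the class is a generator.
It follows that $\Phi(K)$ meets an $A$-translate of $Z_c$.
By equivariance, it meets $Z_c$.
\end{proof}

We call a quadruple $(a, c, e, x)$ {\it admissible} if
\begin{itemize}
\item $a$ and $c$ are as in Lemma \ref{lem:geodesic},
\item $e$ and $x$ are curves in $S - c$ that cross each other, and
\item $e$, regarded as a curve in $\Sigma$, is disk-busting in $V$.
\end{itemize}
This notion involves only $V$ and $\mu$.
Any homeomorphism of $V$ that is the identity near $\mu$ takes admissible quadruples to admissible quadruples, whether or not it extends over $W$.

\begin{proposition}
\label{prop:bound}
Suppose that $G$ is of type $FP_2$.
Then there is a constant $C$ with the following property.
Let $(a, c, e, x)$ be any admissible quadruple such that $e$, regarded as a curve in $S$, is disk-busting in $W_0$.
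Then there are meridians $y$ of $V$ and $w$ of $W_0$ with
\[
\bigl| \tw^\Sigma_e(x, y) - \tw^S_e(x, w) \bigr| \leq C .
\]
\end{proposition}

\begin{proof}
We write $\approx$ for equality up to an additive error that is independent of the quadruple.
Take $\rho$ as in Lemma \ref{lem:geodesic}, and then take $y$, $w$ and the filling curves given by Lemma \ref{lem:map}.
One of the filling curves, say $\alpha$, crosses $e$ in $S$.
In particular, $\alpha$ is not isotopic to $c$.
Since $c$ is a $\rho$-geodesic and $\alpha$ is $\rho$-straight, they form no bigon in $S$.

Let $X$ be the complement in $S$ of a thin open neighborhood of $c$.
It contains $e$ and $x$.
As $p$ and $q$ lie on $c$, it is a $\pi_1$-injective subsurface of both $S$ and $\Sigma$.
The curve $\alpha$ forms no bigon with $\partial X$ in $S$.
It forms none in $\Sigma$ either, since such a bigon would miss $\mu$ and hence lie in $S$.
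Let $\alpha'$ be a component of $\alpha \cap X$ that crosses $e$.
By (T3), the curve $\alpha$ crosses $e$ in $\Sigma$ as well, and
\[
\tw^\Sigma_e(x, \alpha) \approx \tw^X_e(x, \alpha') \approx \tw^S_e(x, \alpha) .
\]

Since $e$ is disk-busting in $V$, the meridian $y$ crosses $e$, and so does some component $y'$ of $y - \mu$.
By (T3) for the subsurface $S^\circ$ of $\Sigma$, followed by (T1) and Lemma \ref{lem:map} (1),
\[
\tw^\Sigma_e(\alpha, y) \approx \tw^{S^\circ}_e(\alpha, y') \approx 0 .
\]
Since $e$ is disk-busting in $W_0$, the meridian $w$ crosses $e$ in $S$.
By (T1) and Lemma \ref{lem:map} (2), we have $\tw^S_e(\alpha, w) \approx 0$.
The triangle inequality now gives
\[
\tw^\Sigma_e(x, y) \approx \tw^\Sigma_e(x, \alpha) \approx \tw^S_e(x, \alpha) \approx \tw^S_e(x, w) . \qedhere
\]
\end{proof}

\section{Proof of the main theorem}
\label{sec:proof}

We prove Theorem \ref{thm:criterion} first, and then deduce Theorem \ref{thm:main} and Corollary \ref{cor:complex}.

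\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Put $a = \partial D'$, $b = \partial D$ and $\mu = \partial E$.
As these three curves together do not separate $\Sigma$, we have $g \geq 3$.
We use the notation of Section \ref{sec:eyeglass}, and construct admissible quadruples that violate the conclusion of Proposition \ref{prop:bound}.

\medskip

\noindent {\it Step} 1. There is a homeomorphism $\psi$ of $\Sigma$, equal to the identity near $a \cup \mu$ and isotopic to the identity on $S$, such that $b' = \psi(b)$ is disk-busting in the handlebody $V'$ obtained by cutting $V$ along $D'$.

\smallskip

The handlebody $V'$ has genus $g - 1 \geq 2$.
The curve $\mu$ is non-separating in $\partial V'$ and is not a meridian of $V'$.
By Lemma \ref{lem:existence}, some curve $z = [\mu, \gamma_1]$ is disk-busting in $V'$.
We may assume that $\Nbd(\mu \cup \gamma_1)$ misses the scars of $D'$.
Then $z$ lies in $S^\circ - a$, and in $S$ it bounds a disk containing $p$ and $q$.
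The meridian $b$ of $V'$ crosses $z$.
By the observation after Lemma \ref{lem:bounded}, we can take $\psi = \tau_z^n$ with $n$ large.

\medskip

\noindent {\it Step} 2. There is an admissible quadruple $(a, c, e, x)$ with $e$ of the form $[b', \gamma]$.

\smallskip

The union $a \cup b'$ does not separate $S$.
So there is a curve $c$ in $S$ that meets $a$ once and misses $b'$.
The complement of $a \cup b' \cup c$ is connected, and hence we can make $c$ pass through $p$ and $q$ without creating new intersections.
Choose a curve $\gamma$ in $S - c$ that meets each of $a$ and $b'$ once.
To obtain it, take a curve that meets $b'$ once and misses $a \cup c$, and band it to a parallel copy of $c$.
Put $e = [b', \gamma]$.
This curve is non-peripheral in $S - c$, so some curve $x$ in $S - c$ crosses it.

It remains to show that $e$ is disk-busting in $V$.
By \eqref{eq:commutator}, it is enough to show that a meridian $y$ of $V$ disjoint from $b'$ crosses $\gamma$.
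If $y$ crossed $a$, then Lemma \ref{lem:wave} would give a meridian of $V'$ disjoint from $b'$, contrary to Step 1.
So we may assume that $y$ lies in $\partial V'$, and then it bounds a disk in $V'$.
By Step 1 again, $y$ bounds a disk in $\partial V'$.
This disk misses $b'$ and contains at least one scar of $D'$.
If it contains just one, then $y$ is isotopic to $a$.
If it contains both, then $y$ separates $a$ from $b'$ in $\Sigma$.
In either case $y$ crosses $\gamma$.

\medskip

\noindent {\it Step} 3. There are a meridian $e_0 \subset S^\circ$ of $V$ and a homeomorphism $\varphi$ of $V$, equal to the identity near $\mu$, such that $e_0$ is disk-busting in $W_0$ and $\varphi(e)$ is isotopic to $e_0$ in $S$.

\smallskip

The curve $b$ is non-separating in $S$.
It is not a meridian of $W_0$, since it is not one of $W$.
By Lemma \ref{lem:existence}, some curve $e_0 = [b, \gamma_0]$ is disk-busting in $W_0$.
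We may assume that $\Nbd(b \cup \gamma_0)$ lies in $S^\circ$.
As $b$ is a meridian of $V$, so is $e_0$.
Put $e_1 = \psi^{-1}(e) = [b, \psi^{-1}(\gamma)]$, which is isotopic to $e$ in $S$.

Let $V''$ be the result of cutting $V$ along $D$.
The surface $\partial V'' - \mu$ is connected, and each of $e_0$ and $e_1$ bounds a disk in it that contains both scars of $D$.
Hence there is an isotopy of $\partial V''$, supported away from $\mu$, whose final map takes $e_1$ to $e_0$ and is the identity on the scars.
We extend it over a collar of $\partial V''$ and glue the scars together again.
This gives a homeomorphism $\varphi$ of $V$ with $\varphi(e_1) = e_0$, which has the required property.

\medskip

\noindent {\it Step} 4. The group $G$ is not of type $FP_2$.

\smallskip

Since $e_0$ is a meridian of $V$, the map $\varphi_k = \tau_{e_0}^k \varphi$ is a homeomorphism of $V$ for every $k$, and it is the identity near $\mu$.
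So the image $(a_k, c_k, e'_k, x_k)$ of $(a, c, e, x)$ under $\varphi_k$ is admissible.
In $S$, the curve $e'_k$ is isotopic to $e_0$, which is disk-busting in $W_0$.
If $G$ were of type $FP_2$, Proposition \ref{prop:bound} would give meridians $y_k$ of $V$ and $w_k$ of $W_0$ such that the two numbers
\[
\tw^\Sigma_{e'_k}(x_k, y_k) = \tw^\Sigma_e \bigl( x, \varphi_k^{-1}(y_k) \bigr)
\quad \text{and} \quad
\tw^S_{e'_k}(x_k, w_k) = \tw^S_{e_0} \bigl( \tau_{e_0}^k(\varphi(x)), w_k \bigr)
\]
differ by at most $C$ for all $k$.
The first is bounded by Lemma \ref{lem:bounded} for $V$, because each $\varphi_k^{-1}(y_k)$ is a meridian of $V$.
The second tends to infinity, by (T2) and Lemma \ref{lem:bounded} for $W_0$.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We begin with (2).
Let $(V_1, W_1; \Sigma_1)$ and $(V_2, W_2; \Sigma_2)$ be the summands.
As $g \geq 3$, we may assume that $\Sigma_1$ has genus at least $2$.
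Take a system of disks that cuts $V_1$ into one ball.
If all their boundaries bounded disks in $W_1$, these disks would cut $W_1$ into a ball, and the summand would be a double.
So the system contains a disk $D$ whose boundary is not a meridian of $W_1$.
Let $D'$ be another disk of the system.
In the same way, $W_2$ contains a non-separating disk $E$ whose boundary is not a meridian of $V_2$.

We regard the three disks as lying in $V$ and $W$, away from the Haken sphere.
They are disjoint, and their boundaries together do not separate $\Sigma$.
Since $\pi_1(W_1)$ injects into $\pi_1(W)$ and $\pi_1(V_2)$ injects into $\pi_1(V)$, the remaining hypotheses of Theorem \ref{thm:criterion} hold.
This proves (2).

If $M$ has no $S^2 \times S^1$ summand, then no summand of the splitting is a double.
So (1) follows from (2) when $g \geq 3$, and from \cite{CK19} when $g = 2$.
A stabilized splitting is the sum of a genus-$(g-1)$ splitting of $M$ and the genus-$1$ splitting of the $3$-sphere.
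Under the hypothesis of (3) neither of them is a double, so (3) also follows from (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:complex}]
By Haken \cite{Hak68}, Waldhausen \cite{Wal68} and Bonahon-Otal \cite{BO83}, every splitting of positive genus of a manifold in the statement is a sum of genus-$1$ splittings.
In particular, there are finitely many of each genus up to homeomorphism, and those of genus at least $2$ are reducible.

A simplex of the sphere complex is represented by disjoint Haken spheres.
They cut the given splitting into splittings of genus at most $2$, with marked points, of summands of $M$.
There are finitely many possibilities for these pieces and for the way they are joined.
Hence the Goeritz group has finitely many orbits of simplices.

The Goeritz group of each piece is finitely presented, by \cite{CK19} in genus $2$ and trivially in lower genus.
By the Birman exact sequence, so is its preimage in the pure mapping class group of the marked surface.
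A subgroup of finite index in the stabilizer of the simplex maps onto the product of these preimages.
The kernel is the free abelian group generated by the twists about the circles of the simplex.
Thus all stabilizers are finitely presented.
If the complex were connected and simply connected, the Goeritz group would be finitely presented by Brown \cite{Bro84}.
This contradicts Theorem \ref{thm:main} (1).
\end{proof}

\begin{remark}
We give the independent check promised in the introduction.
Let $U$ be a handlebody of genus at least $2$, and let $\beta \subset U$ be a boundary-parallel arc with endpoints $p$ and $q$.
Let $B$ be the group of pure braids in $\partial U$ traced by $p$ and $q$ under isotopies of $U$ that return $\beta$ to itself.
It has index two in the isotopy group of the once-stabilized splitting of $U$, which is finitely generated by Scharlemann \cite{Sch13}.
Up to finite index, the groups of \cite{Joh11} and \cite{Igu24} are generated by two copies of this isotopy group, and Johnson conjectured that they form an amalgamated product.
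We show directly that $H_2(B; \Q)$ is infinite-dimensional.
Thus $B$ is not of type $FP_2$, and by \cite[Proposition 2.13]{Bie81} neither is any such amalgam over a finitely presented subgroup.
The use of an abelian cover below is in the spirit of McCullough \cite{McC85}.

Take a genus-$2$ boundary summand $U_1$ of $U$.
Let $J = H_1(U_1) \cong \Z^2$, written multiplicatively, and let $\hat U$ be the cover of $U$ given by the projection $H_1(U) \to J$.
The preimage of $U_1$ is homotopy equivalent to the square grid in the plane.
Its first homology is a free $\Z[J]$-module of rank one.
Represent a generator by a loop $\kappa$ in $\partial \hat U$ that misses the preimages of $p$ and $q$.

For $h \in B$, the loops traced by $p$ and $q$ cobound the singular annulus traced by $\beta$, so they have the same class $[h] \in J$.
Let $\hat h_p$ and $\hat h_q$ be their lifts starting at the ends of a fixed lift of $\beta$.
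Using algebraic intersection numbers in $\partial \hat U$, put
\[
\theta_i(h) = \sum_{j \in J} (\hat h_i \cdot j \kappa) \, j \ \in \Q[J] \qquad (i = p, q).
\]
Then $\theta_i(hh') = \theta_i(h) + [h] \theta_i(h')$.
With the bar denoting the involution $j \mapsto j^{-1}$, it follows that
\[
\Omega(h, h') = \theta_p(h) \, \overline{[h] \theta_q(h')}
\]
is a $2$-cocycle on $B$ with values in the trivial module $\Q[J]$.

Given a primitive element $j \in J$, choose a disk $\Delta$ that cuts $U_1$ into a solid torus whose core represents $j$.
After an isotopy of $\Delta$, the arc $\beta$ is unknotted in a ball $\Delta \times [0, 1]$ and has its ends on $\partial \Delta \times [0, 1]$ at different heights.
Moving $p$, or $q$, once around its circle gives commuting elements $h$ and $h'$ of $B$.
We compute with a grid adapted to $\Delta$.
Up to sign, $\kappa$ is homologous to a unit square of that grid, and the square meets two lifts of $\Delta$, differing by $j$, with opposite signs.
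Hence $\theta_p(h) = \theta_q(h') = \pm j'(1 - j)$ for some $j' \in J$, while $\theta_q(h) = \theta_p(h') = 0$.
The value of $\Omega$ on the torus spanned by $h$ and $h'$ is therefore
\[
\Omega(h, h') - \Omega(h', h) = 2 - j - j^{-1} .
\]
These values span an infinite-dimensional subspace of $\Q[J]$, which proves the claim.
\end{remark}

\end{document}
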